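\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\renewcommand\Re{\mathrm{Re}\,}
\renewcommand\Im{\mathrm{Im}\,}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cA{\mathcal{A}}

\begin{document}
\title{Axisymmetric Stability of Pipe Flow\\ at Every Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\vskip .2in

Hagen--Poiseuille flow in a circular pipe with a no-slip wall is proved to be
stable to axisymmetric disturbances at {\it every} Reynolds number $1/\nu$. The
unknown wall vorticity is eliminated by Green's identity, and the resulting
spectral function is analysed without machine computation. The following results
are obtained: (a) A mode of axial wave number $k$ decays at a rate of at least
$\nu k^2+c_0(\nu+\sqrt{\nu|k|})$, where $c_0>0$ is an absolute constant. (b) The
smallest decay rate is $\nu k^2+(2\sqrt2+o(1))\sqrt{\nu|k|}$ as
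$|k|/\nu\to\infty$, uniformly in $k$. (c) For every $\nu$, small axisymmetric
perturbations of the flow in the infinite pipe decay exponentially under the full
Navier--Stokes equations.

\section{Introduction}

This paper settles the stability of the flow $U(r)e_z$, $U=1-r^2$, in the pipe
$r<1$, $z\in\mathbb R$, with respect to small disturbances whose cylindrical
components $(u^r,u^\vartheta,u^z)$ do not depend on the angle $\vartheta$. A
disturbance satisfies
$$
\partial_tu+U\partial_zu-2ru^re_z+(u\cdot\nabla)u+\nabla p=\nu\Delta u,
\quad \nabla\cdot u=0, \eqno(1.1)
$$
$$
u=0\quad\mathrm{on}\quad r=1, \eqno(1.2)
$$
where $\nu>0$ is arbitrary. Two problems will be treated:

(i) The location of the {\it eigenvalues}, i.e. of the numbers $\lambda$ for which
the linearisation of (1.1), (1.2) has a nonzero axisymmetric solution proportional
to $e^{ikz+\lambda t}$, with $k\ne0$ real.

(ii) The initial value problem for (1.1), (1.2) with small axisymmetric data,
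swirl being allowed.

\paragraph{A. Earlier Results} \ \

Problem (i) goes back to Sexl [2]. Pekeris [3] expressed its characteristic
equation through confluent hypergeometric functions and found the asymptotic form
of the modes concentrated near the axis. The modes concentrated near the wall were
studied in [4], [5]. All the modes found in these works decay, and computations up
to Reynolds number $10^7$ have revealed no instability [6].

The rigorous theory covers the two ends of the range of Reynolds numbers. The
energy method gives stability when $1/\nu$ is small [7]. Chen, Wei and Zhang [8]
proved linear stability when $1/\nu$ is {\it sufficiently large}, for three
dimensional disturbances periodic in $z$; the rate $\sqrt{\nu|k|}$ appears in
their resolvent estimates. For steady axisymmetric solutions see [9], [10]. For
plane Couette flow the whole range was covered by Romanov [11], using estimates,
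partly numerical, for a primitive of the Airy function.

An operator theoretic argument for the absence of growing axisymmetric modes was
put forward by Herron [12], and it is often quoted as a proof. We describe it from
memory: it seeks a sign for the viscous term of the vorticity equation on the
subspace selected by the no-slip condition, and it uses only that $U$ is real.
These ingredients {\it cannot} suffice, since we show in the Appendix that the
same constrained equation has growing modes for another real function $U$. We make
no use of [12], and to our knowledge the estimates (1.4), (1.5) below are not
claimed there.

\paragraph{B. The Method} \ \

Step (a) below has an analogue in [1], where Fokas solves boundary value problems
for PDEs with variable coefficients,
in particular for the Schr\"odinger equation with a potential. Exponentials are
replaced by base functions which are analytic in the spectral parameter, and the
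boundary values that are not prescribed are eliminated by a {\it global
relation}, i.e. by Green's identity with a solution of the adjoint equation. The
elimination divides by a spectral function, whose zeros must be located.

The vorticity in the pipe obeys a Schr\"odinger type equation with an imaginary
potential, and {\it none} of its boundary values is prescribed. We proceed in two
steps.

(a) {\it Eliminate the wall vorticity.} Green's identity, a global relation in the
terminology of [1], leads to the spectral
function
$$
D=\int_0^Xg(x)w(x)dx,\qquad g''=\Big(\frac qx-i\Big)g,\quad g(0)=0,\quad g'(0)=1,
\eqno(1.3)
$$
where $q$ is an affine function of $\lambda$, and $w$ is positive and increasing.
The equation $D=0$ is a form of the classical characteristic equation [3].

(b) {\it Show that $D\ne0$ for $\Re q\ge0$.} This is the new step. For imaginary
$q$ the primitive of $g$ traces a plane curve which first turns to the left and
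then to the right. We prove that all chords of this curve with a given end point
lie in one half plane. The left turning part has increasing radius of curvature,
and it is handled by the classical reasoning behind the Tait--Kneser theorem [13].
On the right turning part, Liouville--Green estimates with explicit constants show
that the last half turn outweighs everything before it. The weight $w$ is then
absorbed by Abel summation, as in the Enestr\"om--Kakeya theorem.

\paragraph{C. Main Results and Plan of the Paper} \ \

Let $\Lambda(\nu,k)$ be the supremum of the real parts of the eigenvalues. There
is an absolute constant $c_0\in(0,1]$ such that
$$
\Lambda(\nu,k)\le-\nu k^2-c_0\big(\nu+\sqrt{\nu|k|}\big)
\quad\mbox{for all }\nu>0,\ k\neq0. \eqno(1.4)
$$
The power $\sqrt{\nu|k|}$ cannot be improved. In fact, uniformly in $k$,
$$
\Lambda(\nu,k)=-\nu k^2-\big(2\sqrt2+o(1)\big)\sqrt{\nu|k|},
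\quad |k|/\nu\to\infty, \eqno(1.5)
$$
so that the first mode of Pekeris is asymptotically the least damped one. For
every $\nu>0$, the solutions of problem (ii) with data small in $H^1$ satisfy
$$
\|u(t)\|_{H^1}\le C_\nu e^{-c_0\nu t/2}\|u(0)\|_{H^1}. \eqno(1.6)
$$

Section 2 derives (1.3), and section 3 contains the half plane theorem,
proposition 3.1. Section 4 proves (1.4)--(1.6), see propositions 4.1--4.3. Section
5 discusses the scope of these results, and the Appendix contains the example
mentioned in A.

\section{The Vorticity Equation}

By complex conjugation we may assume $k>0$. Let
$\cL=\partial_r^2+3r^{-1}\partial_r$, which is the radial Laplacian of
$\mathbb R^4$.

\vskip .1in
\noindent (a) {\it The Base Function}

An axisymmetric solenoidal field proportional to $e^{ikz}$ can be written as
$$
u^r=-ikr\psi,\quad u^z=2\psi+r\psi',\quad u^\vartheta=rv,
$$
with $\psi$, $v$ regular at $r=0$. Its azimuthal vorticity is $-r\Omega$, where
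$$
(\cL-k^2)\psi=\Omega, \eqno(2.1)
$$
and (1.2) becomes $\psi(1)=\psi'(1)=v(1)=0$. The azimuthal vorticity of the basic
flow, divided by $r$, is constant. Consequently the linearised equations decouple,
and they state that both $\Omega$ and $v$ solve
$$
\nu(\cL-k^2)\phi=(\lambda+ikU)\phi. \eqno(2.2)
$$
From now on $\phi(r,\lambda)$ denotes the regular solution of (2.2) with
$\phi(0,\lambda)=1$; it is entire in $\lambda$. Define $X$, $x$, $q$, $g$ by
$$
X=\frac12\sqrt{k/\nu},\quad x=Xr^2,\quad
\lambda=-\nu k^2-ik+2\sqrt{\nu k}\,q,\quad g=x\phi. \eqno(2.3)
$$
Then $g$ is the function appearing in (1.3). The {\it swirl} eigenvalues are the
roots of $g(X)=0$.

\vskip .1in
\noindent (b) {\it The Global Relation}

The function $w=I_1(kr)/(kr)$ is positive and increasing, and $\cL w=k^2w$.
Green's identity for (2.1) gives
$$
\int_0^1\Omega w\,r^3dr=w(1)\psi'(1)-w'(1)\psi(1), \eqno(2.4)
$$
and the rhs vanishes by (1.2). This relation replaces the missing boundary
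condition for $\Omega$. Indeed, in the linearised initial value problem the Laplace
transform of $\Omega$ is a particular solution $\Omega_p$ plus an unknown multiple
of $\phi$, and (2.4) shows that the multiple is
$-\int\Omega_pwr^3dr/\int\phi wr^3dr$. The denominator equals $D/(2X^2)$, where
$w$ is regarded as a function of $x$.

The remaining, {\it meridional}, eigenvalues are exactly the zeros of $D$. For an
eigenfunction $\psi\ne0$ we have $\Omega\ne0$, so $\Omega$ is a nonzero multiple
of $\phi$, and (2.4) gives $D=0$. Conversely, if $D=0$ we solve (2.1) with
$\Omega=\phi$, $\psi(1)=0$, and (2.4) gives $\psi'(1)=0$.

We also record an elementary bound. With norms taken in $L^2(rdr)$, an
eigenfunction satisfies
$$
\lambda\|u\|^2+ik\int_0^1U|u|^2rdr-2\int_0^1u^r\overline{u^z}\,r^2dr
+\nu\|\nabla u\|^2=0. \eqno(2.5)
$$
Incompressibility gives $ru^r=-ik\int_0^ru^zs\,ds$, whence
$\|u^r\|\le k\|u^z\|/2$. Thus $\Re\lambda\le k-\nu k^2$ and $|\Im\lambda|\le2k$,
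so that every eigenvalue satisfies
$$
\Re q\le X,\qquad|\Im q|\le3X. \eqno(2.6)
$$

\section{The Equation with an Imaginary Potential}

We consider
$$
g''=iW(x)g,\quad x_-<x<\infty, \eqno(3.1)
$$
in the following two cases. The first is (1.3) with $q=ib$, and the second will
arise from it in a limit.

(I) $x_-=0$, $W=b/x-1$ with $b$ real, $g(0)=0$, $g'(0)=1$.

(II) $x_-=-\infty$, $W\not\equiv0$ is real, affine and non-increasing, and
$g\not\equiv0$ decays at $-\infty$.

Let $\cM(X)$ be the set of nonzero measures $\mu=\alpha\delta_X+w(x)dx$ on
$(x_-,X]$, where $\alpha\ge0$ and where $w\ge0$ is non-decreasing and integrable
near $X$.

\paragraph{Proposition 3.1} In both cases, $\int g\,d\mu\ne0$ for every $X>x_-$
and every $\mu\in\cM(X)$.

\paragraph{Proof} \ \

Write $\rho=|g|$ and $g'/g=A+iB$. Since $(\rho\rho')'=|g'|^2$ and
$\rho\rho'\to0$ at $x_-$, we have $\rho>0$ and $A>0$. Equation (3.1) yields
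$$
A'=B^2-A^2,\quad B'=W-2AB,\quad \rho''=B^2\rho,\quad(\rho^2B)'=W\rho^2.
\eqno(3.2)
$$
In particular $\rho$ is increasing and convex. As $x\to x_-$ we have $A\sim1/x$,
$B=O(1)$ in case (I). In case (II), $g$ is an exponential or an Airy function,
and $A+iB\sim(iW)^{1/2}$.

Let $I(x)=\int_x^Xg$. It is enough to find a real $\tau$ such that
$$
\Im(e^{i\tau}I(x))>0\quad\mbox{for }x_-\le x<X,\qquad\Im(e^{i\tau}g(X))\ge0.
\eqno(3.3)
$$
Indeed, $g(X)\ne0$, and
$\int g\,d\mu=\alpha g(X)+w(x_-)I(x_-)+\int I\,dw$.

\paragraph{1. The Left Turning Part} \ \

If $W<0$ everywhere we replace $g$ by $\bar g$, after which $W$ is positive and
non-increasing. If $W>0$ everywhere then $B>0$, and we put $x_0=\infty$. In the
remaining cases $W$ is decreasing and convex, and it vanishes at a point $x_c$. By
the last equation in (3.2) there is then a finite $x_0>x_c$ with $B>0$ for $x<x_0$
and $B<0$ for $x>x_0$.

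For $S=3AB-W$, equations (3.2) give
$$
(\rho^3S)'=\rho^3(3B^3-W'),\qquad(\rho/B)'=\rho S/B^2. \eqno(3.4)
$$
Since $\rho^3S\to0$ at $x_-$, we find that $S>0$ and that $\rho/B$ is strictly
increasing on $(x_-,x_0)$. Let $x_-\le x<y\le x_0$, and use as variable of
integration the angle $t(x)=\int_x^yB$. Then
$$
\Im\Big(\frac{\overline{g(y)}}{\rho(y)}\int_x^yg\Big)
=-\int_0^{t(x)}\frac\rho B\,\sin t\,dt<0, \eqno(3.5)
$$
because $\rho/B$ is a positive and strictly decreasing function of $t$. This
proves (3.3) when $X\le x_0$.

Now let $X>x_0$. Multiplying $g$ by a constant, we arrange that
$g=\rho e^{-i\theta}$ for $x\ge x_0$, where $\theta$ increases from
$\theta(x_0)=0$. By (3.5) with $y=x_0$,
$$
\Im\int_x^yg<0\quad\mbox{if }\ x_-\le x<y,\quad y>x_0,\quad\theta(y)\le\pi.
\eqno(3.6)
$$
This proves (3.3) when $\theta(X)\le\pi$. In the rest of the proof
$\theta(X)>\pi$.

\paragraph{2. The Critical Layer} \ \

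Put $\omega=-W$; this function is increasing and concave. Translating and
rescaling $x$ preserves the form of (3.1), so we may assume that $x_c=0$ and
$\omega(x_0)=x_0$. Concavity gives
$$
W'\le-1\ \ (x\le0),\qquad\omega\ge x\ \ (0\le x\le x_0),\qquad
\omega\le x,\ \ \omega'\le1\ \ (x\ge x_0).
$$
We claim that on $(x_-,0]$
$$
B<\sqrt2A,\qquad A>\max\big(\sqrt{W/3},\,12^{-1/3}\big). \eqno(3.7)
$$
Both inequalities hold near $x_-$. The first persists, since $W<3AB$ implies
$(A/B)'>B(1-2A^2/B^2)$. For the second, note that $\rho$ lies above its tangents
and tends to zero at $x_-$. Hence (3.4) gives
$$
\rho^3S>\int_{x_-}^x\rho^3\ge\frac{\rho^3}{4A},\qquad\mbox{i.e.}\qquad
3AB>W+\frac1{4A}.
$$
At a first point where the second inequality fails we would have $3A^2=W$ or
$12A^3=1$. In either case $B>A$, so $A'>0$. This is impossible, because the maximum
in (3.7) is non-increasing.

Let $\ell(x)=\int_{x_-}^x\rho$. By (3.7) and $W\ge-x$,
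$$
\frac{\ell(0)}{\rho(0)}\le\int_0^\infty
\exp\Big(-\frac{2t^{3/2}}{3\sqrt3}\Big)dt=\frac{3\,\Gamma(5/3)}{2^{2/3}}<1.71,
\qquad A(0)>0.436.
$$
For $x\ge0$, convexity gives $\int_0^x\rho\le x(\rho(0)+\rho(x))/2$ and
$\rho(x)\ge\rho(0)(1+A(0)x)$. Therefore
$$
\frac{\ell(x)}{\rho(x)}\le\frac x2+\frac{1.71+x/2}{1+0.436x},\quad x\ge0.
\eqno(3.8)
$$
Moreover $\rho(x)^2\ge4A(0)x\rho(0)^2$, so that
$$
B(0)=\rho(0)^{-2}\int_0^{x_0}\omega\rho^2\ge\frac43A(0)x_0^3 .
$$
By (3.7) it follows that $x_0^3<3\sqrt2/4$, and thus
$$
\xi_0:=\tfrac23x_0^{3/2}<0.7. \eqno(3.9)
$$

\paragraph{3. The Right Turning Part} \ \

For $x\ge x_0$ introduce
$$
s=\int_{x_0}^x\sqrt\omega,\quad\xi=\xi_0+s,\quad
\varepsilon=\frac{\omega_\xi}{2\omega}=\frac{\omega'}{2\omega^{3/2}},\quad
\gamma=e^{-i\pi/4}.
$$
Since $\omega'\le1$ is non-increasing,
$\omega^{3/2}=\frac32\xi_0+\frac32\int_{\xi_0}^\xi\omega'd\xi\ge\frac32\omega'\xi$.
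Also $L=x\sqrt\omega$ satisfies $L_\xi=1+\varepsilon L$,
$L(\xi_0)=\frac32\xi_0$. Hence
$$
0<\varepsilon\le\frac1{3\xi},\qquad L\le\frac32\xi. \eqno(3.10)
$$
Let $m=g_\xi/g=(A+iB)/\sqrt\omega$, $a=\Re m$, and
$\zeta=(\gamma-m)/(\gamma+m)$. We have $|\zeta|<1$, because $A>0\ge B$. The
equation $m_\xi=\gamma^2-m^2-\varepsilon m$ gives
$$
\zeta_\xi=-2\gamma\zeta+\frac\varepsilon2(1-\zeta^2),\qquad
g=C\omega^{-1/4}(1+\zeta)\exp\Big(\gamma\xi+\frac12\int\varepsilon\zeta\,d\xi\Big).
\eqno(3.11)
$$
Its imaginary part gives $\theta_{\xi\xi}=1-(2a+\varepsilon)\theta_\xi\le1$, so
$\theta\le s^2/2$. We mark by a star the point where $s=3/2$. Thus
$$
1.5\le\xi_*\le2.2,\qquad\theta_*\le9/8. \eqno(3.12)
$$

By (3.10) and (3.11), almost everywhere
$$
|\zeta|_\xi\le-\sqrt2|\zeta|+\frac{1-|\zeta|^2}{6\xi}. \eqno(3.13)
$$
Let $P=1+s+s^2/2$. Since $\xi>s$, the function $1/P$ is a strict supersolution of
(3.13) for $0<s\le6$; indeed
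$$
\sqrt2P-P_s=(\sqrt2-1)(1+s)+\frac{s^2}{\sqrt2}>\frac{2+2s+s^2+s^3/4}6
=\frac{P^2-1}{6s}.
$$
For $s\ge6$ the constant $1/P(6)=1/25$ is a supersolution. Therefore
$$
|\zeta|\le\frac8{29}\ \ (s\ge1.5),\qquad|\zeta|\le\frac15\ \ (s\ge2),\qquad
|\zeta|\le\frac1{10}\ \ (s\ge3.5). \eqno(3.14)
$$
Dividing (3.13) by $\xi$ and integrating by parts, we also find
$$
\frac12\int_{\xi_*}^\infty\varepsilon|\zeta|\,d\xi
\le\frac{|\zeta_*|+1/6}{6\sqrt2\,\xi_*}<0.035. \eqno(3.15)
$$

We next show that
$$
N:=\frac{\ell\sqrt\omega}\rho\Big(1+\frac{5.1}\xi\Big)^{1/2}\le7.5,
\quad\xi\ge\xi_*. \eqno(3.16)
$$
The rhs of (3.8) divided by $x$ is decreasing, and $x\ge L^{2/3}$. Hence
$$
\frac{\ell\sqrt\omega}\rho\le\frac L2+L^{1/3}\,\frac{1.71+L^{2/3}/2}{1+0.436L^{2/3}}.
$$
This expression increases with $L$, so at $\xi_*$ we may replace $L$ by
$\frac32\xi_*\in[2.25,3.3]$. On this interval the last fraction is at most $1.47$,
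and $L/2+1.47L^{1/3}\le2.12\sqrt L$. Thus
$N_*\le2.12\sqrt{1.5\cdot7.3}<7.1$.

The point $m=\gamma(1-\zeta)/(1+\zeta)$ lies on the circle with centre
$\gamma(1+|\zeta|^2)/(1-|\zeta|^2)$ and radius $2|\zeta|/(1-|\zeta|^2)$. By (3.14)
we therefore have $a\ge0.22$ for $s\ge1.5$, and $a\ge0.34$ for $s\ge2$.
Differentiating $N$ and using (3.10),
$$
N_\xi\le\Big(1+\frac{5.1}\xi\Big)^{1/2}
-\Big(a-\frac{2\xi-5.1}{6\xi(\xi+5.1)}\Big)N\le2.1-(a-0.02)N.
$$
Wherever $N\ge7$, this gives $N_\xi\le0.7$ for $1.5\le s\le2$, and $N_\xi<0$ for
$s\ge2$. This proves (3.16).

\paragraph{4. The Last Half Turn} \ \

We attach the subscript $1$ to values at $X$, and we verify (3.3) with
$\tau=\theta_1$. Its second part is clear. Let $x_2>x_0$ be the point where
$\theta$ equals $\theta_2:=\theta_1-\pi$. For $x_2\le x<X$,
$$
\Im(e^{i\theta_1}I(x))=\int_x^X\rho\sin(\theta_1-\theta)>0 .
$$
Let $E$ be the value of this integral for $x=x_2$. It remains to prove that
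$$
\Im\Big(e^{i\theta_2}\int_x^{x_2}g\Big)<E,\quad x_-\le x<x_2. \eqno(3.17)
$$
A hat will denote values at $\hat x=\max(x_2,x_*)$; note that $\hat x<X$ by
(3.12). The lhs of (3.17) is at most
$$
e^{\theta_2-\hat\theta}\,\hat\ell. \eqno(3.18)
$$
This is obvious if $x_2\ge x_*$. Otherwise $\theta_2<9/8<\pi/2$, and (3.6) bounds
the lhs by $\hat\ell\sin\theta_2$. Then (3.18) follows from
$e^{-\theta_2}\sin\theta_2\le e^{-\pi/4}/\sqrt2<e^{-9/8}$.

To estimate $E$ we integrate $\omega g=ig''$ over $[x_2,X]$, which gives
$$
\int_{x_2}^X\omega\rho\sin(\theta_1-\theta)=\rho'(X)+\rho'(x_2).
$$
Since $\omega$ is increasing,
$$
E\ge\rho_1a_1/\sqrt{\omega_1}. \eqno(3.19)
$$
By (3.11) and (3.15), the quantity $\theta-\xi/\sqrt2+\arg(1+\zeta)$ varies by
less than $0.035$ on $\xi\ge\xi_*$. There $|\arg(1+\zeta)|\le\arcsin(8/29)<0.28$.
Consequently
$$
\xi_1-\xi_*\ge\sqrt2\,(\pi-9/8-0.56-0.035)>2 .
$$
Thus $|\zeta_1|\le0.1$ by (3.14), and
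$$
\xi_1-\hat\xi\le\sqrt2\,(\pi+0.28+0.101+0.035)<5.1. \eqno(3.20)
$$

Put $\beta=\arg(1+\zeta)$ and $j=|1+\zeta|e^\beta$. We add the real and imaginary
parts of the logarithm of the second equation in (3.11). Since
$\Re\gamma+\Im\gamma=0$ and $0.035\sqrt2<0.05$, we obtain
$$
\rho_1\omega_1^{1/4}\ge\hat\rho\,\hat\omega^{1/4}\,
e^{\theta_1-\hat\theta-0.05}\,j_1/\hat j. \eqno(3.21)
$$
We have $|1+\zeta|=\cos\beta+\Re(\zeta e^{-i\beta})$ and
$\sin\beta=\Im(\zeta e^{-i\beta})$, so
$$
\log\hat j\le\sqrt2|\hat\zeta|+|\hat\beta-\sin\hat\beta|<0.395 .
$$
Also
$$
a_1j_1=e^{\beta_1}\Re\big(\gamma(1-\zeta_1)e^{-i\beta_1}\big)
\ge e^{\beta_1}\big(\cos(\pi/4+\beta_1)-0.1\big)>0.58 .
$$
Here the last function is concave for $|\beta_1|\le0.101$, so it suffices to check
the two end points. Finally, (3.10) and (3.20) give
$(\omega_1/\hat\omega)^{3/4}\le(1+5.1/\hat\xi)^{1/2}$. Inserting these bounds into
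(3.19), (3.21), and using (3.16), we find
$$
E\ge0.58\,e^{-0.445}\,e^{\theta_1-\hat\theta}\,\frac{\hat\ell}{\hat N}
\ge\frac{0.37\,e^\pi}{7.5}\,e^{\theta_2-\hat\theta}\,\hat\ell
>1.1\,e^{\theta_2-\hat\theta}\,\hat\ell.
$$
Comparison with (3.18) proves (3.17). \hfill QED

\paragraph{Remark 3.1} Once $q$ and $X$ are fixed, the wave number enters (1.3)
only through the weight $w$. Proposition 3.1 allows every increasing weight, and
this is why the estimates below are uniform in $k$. The swirl modes correspond to
$\mu=\delta_X$.

\section{The Stability of Pipe Flow}

\subsection{Bounded Values of $k/\nu$}

\paragraph{Proposition 4.1} Every eigenvalue satisfies $\Re\lambda<-\nu k^2$.
Furthermore, for each $X_0$ there is $c>0$ such that
$\Lambda(\nu,k)\le-\nu k^2-c\nu$ whenever $X\le X_0$.

\paragraph{Proof} \ \

If $\Re q\ge0$ then
$$
\Re(g'\bar g)(x)=\int_0^x\Big(|g'|^2+\frac{\Re q}y|g|^2\Big)dy \eqno(4.1)
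$$
is positive, so $q$ is not a swirl eigenvalue.

For the meridional modes, put $\eta=Xq$ and $y=r^2$. Then
$\Re\lambda=-\nu k^2+4\nu\,\Re\eta$, and $G=y\phi$ satisfies
$$
G_{yy}=(\eta/y-iX^2)G,\quad G(0)=0,\quad G_y(0)=1.
$$
Fix $k$ and vary $\nu$. The function $\int_0^1Gw\,dy$ is entire in $(\eta,X^2)$,
and it is positive at $(0,0)$. By (2.6), its zeros with $\Re\eta\ge0$ satisfy
$|\eta|\le4X^2$, so there are none for small $X$. By proposition 3.1 it has no
zeros on $\Re\eta=0$ for any $X>0$. Rouch\'e's theorem shows that the number of
zeros in $\Re\eta>0$ is locally constant in $X$, and hence always zero.

If the second assertion were false, there would be eigenvalues with $X_n\le X_0$
and $\Re\eta_n\to0$. Each satisfies $\int G_nd\mu_n=0$ for a probability measure
$\mu_n\in\cM(1)$. By (2.6) we may assume that $X_n\to X$, that $\eta_n\to\eta$ with
$\Re\eta=0$, and that $\mu_n\to\mu$ weakly on $[0,1]$. Convexity of the
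distribution functions is preserved, so $\mu\in\cM(1)$, and $\int G\,d\mu=0$. If
$X>0$ this contradicts proposition 3.1. If $X=0$ then $\eta=0$ and $G=y$, which is
also impossible. \hfill QED

\subsection{Large Values of $k/\nu$}

\paragraph{Proposition 4.2} Let $0<d<\sqrt2$ and $\gamma=e^{-i\pi/4}$. There is
$X_d$ such that, for $X\ge X_d$ and every $\mu\in\cM(X)$, the function
$q\mapsto\int g\,d\mu$, with $g$ as in (1.3), has no zero in the strip
$-\sqrt2+d\le\Re q\le0$, and has a zero in the disc $|q+2\gamma|<d$. Consequently
(1.4) and (1.5) hold.

\paragraph{Proof} \ \

It suffices to show that any sequences $X_n\to\infty$, $\mu_n\in\cM(X_n)$, and
$q_n$ in the strip, have a subsequence along which $q_n$ is not a zero and the disc
contains a zero.

We use the following remark. Let $s$ be a positive multiple of $X_n-x$, so that
$\mu_n$ becomes an atom at $s=0$ plus a non-increasing density. Suppose that
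$G_n(s)\to G(s)$ locally uniformly on $[0,\infty)$, and that
$|G_n|\le Ce^{-2cs}$. Normalise $\mu_n$ by $\int e^{-cs}d\mu_n=1$. The densities
are then uniformly bounded for $s\ge1$, so the measures $e^{-cs}\mu_n$ are tight.
Along a subsequence
$$
\int G_n\,d\mu_n\to\int G\,d\mu, \eqno(4.2)
$$
where $\mu\neq0$ is again an atom at $0$ plus a non-increasing density.

\paragraph{1. Bounded $q$} \ \

In terms of Kummer's function, $g=xe^{-\gamma x}M(1+h,2,2\gamma x)$, where
$h=q/(2\gamma)$. Its asymptotics [14, \S13.7] give
$$
2\gamma g(x)=e^{\gamma x}(2\gamma x)^h\Big(\frac1{\Gamma(1+h)}+o(1)\Big),
\quad x\to\infty,
$$
locally uniformly in $q$. Therefore
$$
G_n(s)=2\gamma e^{-\gamma X_n}(2\gamma X_n)^{-h}g(X_n-s)
\to\frac{e^{-\gamma s}}{\Gamma(1+h)},\qquad|G_n|\le Ce^{-s/2},
$$
and (4.2) holds locally uniformly in $q$. We have $\int e^{-\gamma s}d\mu\ne0$ by
case (II) of proposition 3.1. The zeros of the limit are thus
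$q=-2\gamma,-4\gamma,\dots$, with real parts $-\sqrt2,-2\sqrt2,\dots$. Hurwitz's
theorem provides the zero in the disc, and it excludes zeros $q_n$ which remain in
a bounded part of the strip.

\paragraph{2. Unbounded $q$} \ \

Let $-2\le\Re q\le0$ and $b=\Im q$, with $|b|\to\infty$. Put $W=b/x-1$ and
$\kappa=|W|^{1/2}+|W'|^{1/3}$. Then
$$
x\kappa^2\ge|b-x|+|b|^{2/3}x^{-1/3}\to\infty
$$
uniformly in $x$, and so $x\kappa\to\infty$ uniformly for $x\ge1/4$. Since
$|W''|=2|W'|/x$, the function $s\mapsto g(x-s/\kappa(x))$ solves, on bounded
intervals of $s$ and uniformly for $x\ge1/4$, an equation
$$
G_{ss}=\big(i(w_0+w_1s)+o(1)\big)G, \eqno(4.3)
$$
where $w_0=W/\kappa^2$, $w_1=-W'/\kappa^3$, and $|w_0|^{1/2}+|w_1|^{1/3}=1$.

The limiting equations form a compact family, and none of them has a nonzero
constant solution. Hence there is $c>0$ such that, for large $|b|$,
$$
\int_J|g'|^2\ge c\Big(\kappa(x)^2\int_J|g|^2+\kappa(x)|g(x)|^2\Big),
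\quad J=[x-1/\kappa(x),x].
$$
On each such interval the second term in (4.1) is absorbed by half of the first.
The same is true on $[0,x']$ for $x'\le1/4$, because
$|g(y)|^2\le y\int_0^y|g'|^2$. Decomposing $[0,x]$ from the right into intervals
of these two kinds, we conclude that $\rho=|g|$ is increasing, and that
$\rho'/\rho\ge c\kappa/2$ for $x\ge1/4$.

For $y\le X$ we have $|W'(y)|\ge|W'(X)|$ and $|W(y)|\ge|y-b|/X$. Thus the mean of
$\kappa$ over any interval $[x,X]$ is at least a fixed multiple of $\kappa(X)$. It
follows that
$$
G_n(s)=g(X_n-s/\kappa(X_n))/g(X_n)
$$
decays exponentially in $s$, uniformly in $n$. By (4.3) a subsequence converges to
a decaying solution of $G_{ss}=i(w_0+w_1s)G$ with $G(0)=1$. Here $w_1\ge0$. This
is clear if $b>0$, while if $b<0$ then $|W|\ge1$ and $|W'(X_n)|\le|W(X_n)|/X_n$, so
$w_1=0$. Case (II) of proposition 3.1, with $x=-s$, shows that the limit in (4.2)
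is not zero. Hence $q_n$ is not a zero for large $n$.

Equation (1.5) now follows from (2.3) and the first part of proposition 4.1. It
implies (1.4) for large $X$, and the second part of proposition 4.1 gives (1.4) for
the remaining $X$. \hfill QED

\subsection{The Nonlinear Problem}

Let $V$ be the space of axisymmetric solenoidal fields in $H^1_0$ of the infinite
pipe, let $H$ be its closure in $L^2$, and let $\cA$ be the Stokes operator on
$H$. It is self-adjoint and strictly positive, and $D(\cA^{1/2})=V$.

\paragraph{Proposition 4.3} For every $\nu>0$ there are $\delta_\nu,C_\nu>0$ with
the following property. If $u(0)\in V$ and $\|u(0)\|_{H^1}\le\delta_\nu$, then
(1.1), (1.2) has a unique solution $u\in C([0,\infty);V)$, and it satisfies (1.6).

\paragraph{Proof} \ \

Fix $\lambda$ with $\Re\lambda>-c_0\nu$. We first show that $\lambda$ is in the
resolvent set of the linearised operator on $H$. Take the Fourier transform in $z$.
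The swirl equation is coercive uniformly in $k$, since the Dirichlet eigenvalues of
$-\cL$ exceed $1$. For large $|k|$ the meridional equation is also coercive, by the
estimates following (2.5).

For bounded $k$ we use $\psi$, regarded as a radial function on the unit ball of
$\mathbb R^4$. The corresponding field has
$\|u\|^2=\int(|\psi'|^2+k^2|\psi|^2)r^3dr$, and the operator to be inverted is
$$
\nu(\cL-k^2)^2-(\lambda+ikU)(\cL-k^2):\ H^2_0\to H^{-2}.
$$
It is Fredholm of index zero, and it depends continuously on $k\in\mathbb R$. It is
injective for $k\ne0$ by (1.4). It is injective for $k=0$ because an element of its
kernel would give $\lambda=-\nu\|\cL\psi\|^2/\|\psi'\|^2<-\nu$. Its inverse is
therefore uniformly bounded on bounded sets of $k$, and Plancherel's theorem yields
a bounded resolvent on $H$.

We now apply the principle of linearised stability [15, Theorem 5.1.1]. It concerns
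an equation $u_t+\nu\cA u=Ku+F(u)$ in a space $Y$, where $\cA$ is sectorial,
$K:Y^\alpha\to Y$ is linear and bounded, $\alpha<1$, and $F:Y^\alpha\to Y$ is
locally Lipschitz with $\|F(u)\|_Y=o(\|u\|_{Y^\alpha})$. If the spectrum of
$K-\nu\cA$ lies in $\Re\lambda<-\sigma<0$, then small data give unique global
solutions with $\|u(t)\|_{Y^\alpha}\le Ce^{-\sigma t}\|u(0)\|_{Y^\alpha}$.

Take for $Y$ the dual of $D(\cA^{1/4})$, and $\alpha=3/4$, so that $Y^\alpha=V$.
The lower order linear terms of (1.1) define a bounded operator $K:V\to H$. The
nonlinear term is a bounded quadratic map from $V$ to $L^{3/2}$, and hence to $Y$,
because $D(\cA^{1/4})\subset L^3$. The resolvent equation with a rhs $f\in Y$
reduces to one with a rhs in $H$ upon subtracting $(\nu\cA)^{-1}f$ from the
unknown. Thus the spectral condition holds with $\sigma=c_0\nu/2$. \hfill QED

\section{Discussion and Generalisations}

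For the Schr\"odinger equation with a real potential treated in [1], the zeros of
the spectral functions are governed by a self-adjoint operator. In pipe flow the
potential is imaginary, and the global relation produces an {\it integral} of the
base function instead of a boundary value. Its zeros have been located here by
following the phase of the base function. The argument uses the monotonicity and
the convexity of $W$, and thus the shape of the velocity profile.

Four further comments are in order.

1. Disturbances which depend on $\vartheta$ are {\it not} treated. For them the
vorticity equation does not decouple from the velocity. They are covered by [8] at
high Reynolds numbers, and their stability at all Reynolds numbers remains open.

2. The constants $c_0$ and $\delta_\nu$ come from compactness arguments and are not
explicit. The inequality $\Re\lambda<-\nu k^2$ involves no such constant.

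3. If the wall satisfies the Navier condition $u^z=-l\,\partial_ru^z$ with $l>0$,
the basic flow changes by a constant, and (2.4) becomes
$$
\int_0^1\Omega w\,r^3dr+l\,w(1)\Omega(1)=0 .
$$
This is again an integral against a measure in $\cM(X)$, and (2.5) only acquires a
dissipative boundary term. The proof of proposition 4.1 therefore gives
$\Re\lambda<-\nu k^2$ for the meridional modes with any slip length.

4. Proposition 4.3 also holds in a periodic pipe of any period, for perturbations
with zero flux. In the proof, $k$ is then restricted to a lattice.

\section*{Appendix -- The Role of the Profile}

We show that there are a smooth real function $U$ and numbers $\nu,k,\lambda>0$ for
which the regular solution of (2.2) satisfies $\int_0^1\phi wr^3dr=0$. For such a
$U$, equation (2.2) is not the stability equation of a flow. The point is that
stability cannot be deduced from (2.2), (2.4) and the reality of $U$ alone.

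For a general $U$, the substitution $x=Xr^2$, $g=x\phi$, with $\nu=k/(4X^2)$, gives
$$
g''=\Big(\frac\sigma x+iW\Big)g,\qquad\sigma=\frac{k^2+\lambda/\nu}{4X},
\qquad W=\frac{XU}x. \eqno(A.1)
$$
First let $\sigma=0$, let $w$ be constant, and let $W$ be a real combination of
three delta functions, the first of which is at $x=1$. Then $g$ is piecewise
linear, and $g=x$ on $[0,1]$. Put $F=\int_0^xg$. A delta function leaves
$A=\Re(g'/g)>0$ unchanged, and it can be chosen to give $\Im(g'/g)$ any value. If
this value is $t/l$, the following segment of length $l$ acts by
$$
g\mapsto g\,(1+Al+it),\qquad F\mapsto F+\tfrac12\,l\,g\,(2+Al+it). \eqno(A.2)
$$
Take $t=2$ on the first two segments. Let the first be short, and the second much
shorter. At their end $g$ is close to $(1+2i)^2=-3+4i$ and $F$ is close to $1/2$,
so $\Re(F/g)<0$. The equation
$$
\tfrac12\,l\,(2+Al+it)=-F/g
$$
then has a nondegenerate solution $l>0$, $t\in\mathbb R$. With this choice of the
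third segment, $F$ vanishes at its end point, which we call $X$.

By degree theory in the variables $(l,t)$, the zero of $\int_0^Xgw\,dx$ survives
when the delta functions are replaced by narrow smooth bumps and $\sigma,k$ are
given small positive values. Choosing $k^2<4X\sigma$ gives $\lambda>0$, with the
smooth profile $U=xW/X$.

\begin{thebibliography}{99}

\bibitem{1} A.S. Fokas, Boundary value problems for linear PDEs with variable
coefficients, arXiv:math/0412029.

\bibitem{2} T. Sexl, Zur Stabilit\"atsfrage der Poiseuilleschen und Couetteschen
Str\"omung, Ann. Phys. {\bf 83} (1927).

\bibitem{3} C.L. Pekeris, Stability of the laminar flow through a straight pipe of
circular cross-section to infinitesimal disturbances which are symmetrical about
the axis of the pipe, Proc. Nat. Acad. Sci. {\bf 34} (1948).

\bibitem{4} G.M. Corcos and J.R. Sellars, On the stability of fully developed flow
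in a pipe, J. Fluid Mech. {\bf 5} (1959).

\bibitem{5} A. Davey and P.G. Drazin, The stability of Poiseuille flow in a pipe,
J. Fluid Mech. {\bf 36} (1969).

\bibitem{6} A. Meseguer and L.N. Trefethen, Linearized pipe flow to Reynolds
number $10^7$, J. Comput. Phys. {\bf 186} (2003).

\bibitem{7} D.D. Joseph and S. Carmi, Stability of Poiseuille flow in pipes,
annuli, and channels, Quart. Appl. Math. {\bf 26} (1969).

\bibitem{8} Q. Chen, D. Wei and Z. Zhang, Linear stability of pipe Poiseuille flow
at high Reynolds number regime, Comm. Pure Appl. Math. {\bf 76} (2023).

\bibitem{9} Y. Wang and C. Xie, Uniform structural stability of Hagen--Poiseuille
flows in a pipe, Comm. Math. Phys. {\bf 393} (2022).

\bibitem{10} K. Sha, Y. Wang and C. Xie, Rigidity of Hagen--Poiseuille flows in a
straight pipe, arXiv:2612.01767.

\bibitem{11} V.A. Romanov, Stability of plane-parallel Couette flow, Funct. Anal.
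Appl. {\bf 7} (1973).

\bibitem{12} I.H. Herron, Observations on the role of vorticity in the stability
theory of wall bounded flows, Stud. Appl. Math. {\bf 85} (1991).

\bibitem{13} \'E. Ghys, S. Tabachnikov and V. Timorin, Osculating curves: around
the Tait--Kneser theorem, Math. Intelligencer {\bf 35} (2013).

\bibitem{14} F.W.J. Olver et al. (eds.), {\it NIST Handbook of Mathematical
Functions}, Cambridge University Press (2010).

\bibitem{15} D. Henry, {\it Geometric Theory of Semilinear Parabolic Equations},
Lecture Notes in Mathematics {\bf 840}, Springer (1981).

\end{thebibliography}

\end{document}
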